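# Sampling Colorings of Locally Sparse Graphs with Δ + O(1) Colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jerrum's conjecture predicts that proper $q$-colorings of graphs of maximum degree $\Delta$ can be sampled efficiently as soon as $q$ exceeds the uniqueness threshold of the $\Delta$-regular tree. We prove this up to an additive constant for all triangle-free graphs, and more generally for all graphs in which no edge lies in more than $\eta\Delta$ triangles, where $\eta>0$ is an absolute constant. On these graphs, Glauber dynamics has spectral gap $\Omega\big(\frac{q-\Delta}{qn}\big)$ whenever $q\ge\Delta+C_0$, for an absolute constant $C_0$. Since approximate counting on triangle-free graphs is NP-hard for even $4\le q<\Delta$, this locates the computational threshold to within $O(1)$ colors.

The proof uses Weitz's two-spin recursion only inside a single color class, and recombines the color classes in $L^2$. A central component is a hardcore spectral gap that is linear in the distance to criticality and that gains from triangles and 4-cycles. These gains pay for the errors that the same cycles cause in the coloring model.

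## 1 Introduction

Let $G=(V,E)$ be an $n$-vertex graph of maximum degree at most $\Delta$, and let $\mu$ be the uniform distribution over its proper $q$-colorings. We would like to sample from $\mu$ and to estimate the number of colorings. For the hardcore model, the complexity of these tasks is decided by the $\Delta$-regular tree [Wei06, Sly10]. For colorings, the tree has a unique Gibbs measure when $q\ge\Delta+1$ [Jon02], and the corresponding algorithmic statement is a central open problem.

**Conjecture 1.1** (Jerrum [Jer95]). *Sampling and approximate counting admit polynomial-time algorithms when $q\ge\Delta+1$, and Glauber dynamics mixes in polynomial time when $q\ge\Delta+2$.*

Strong spatial mixing on trees is known for $q\ge\Delta+3$ [CLMM23], so one would like to transfer it to graphs as Weitz did. Liu, Mani and Pernice [LMP24] showed that no Weitz-style gadget does this for general multispin systems, and asked what could replace it. Their counterexamples do not include colorings, but no such gadget is known for colorings either.

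In this paper, we reach the tree threshold without a multispin gadget. Informally:

> *Unless some edge lies in a linear number of triangles, the cycles of a graph cost only a constant number of colors.*

### 1.1 Background and Main Results

**Notation.** We write $u\sim v$ for adjacent vertices, $u\not\sim v$ for distinct nonadjacent vertices, and $N[v]=N(v)\cup\{v\}$. Sums over pairs are over ordered pairs. Given a coloring $\sigma$, let $A_v$ be the set of colors absent from $N(v)$, and let $a_v=|A_v|$. Let $\mathbb E_v$ be conditional expectation given $\sigma_{V-v}$, and put
$$Q_v=\mathrm{Id}-\mathbb E_v,\qquad L=\sum_vQ_v,\qquad \mathcal E(\varphi)=\sum_v\|Q_v\varphi\|^2,$$
with norms in $L^2(\mu)$. *Glauber dynamics* is the chain $\mathrm{Id}-L/n$. The letter $C$ denotes absolute constants that may change from line to line.

**Theorem 1.2.** *There are absolute constants $\eta>0$ and $C_0$ with the following property. Suppose $q\ge\Delta+C_0$ and every edge of $G$ lies in at most $\eta q$ triangles. Then Glauber dynamics has spectral gap at least $\frac{q-\Delta}{C_0qn}$. In particular, it is within total variation distance $\epsilon$ of $\mu$ after*
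$$O\Big(\frac{qn}{q-\Delta}\big(n\log q+\log(1/\epsilon)\big)\Big)$$
*steps.*

The degree is arbitrary and may grow with $n$. The hypothesis is preserved by deleting edges, so the reduction from counting to sampling in [Jer95] applies. The second half of the following corollary is the hardness theorem of Galanis, Štefankovič and Vigoda [GŠV15].

**Corollary 1.3.** *Counting $q$-colorings of triangle-free graphs of maximum degree $\Delta$ admits an FPRAS if $q\ge\Delta+C_0$. If $q$ is even and $4\le q<\Delta$, it admits none unless $\mathsf{NP}=\mathsf{RP}$.*

We do not prove Conjecture 1.1 in full. Our $C_0$ is very large, and graphs with an edge in more than $\eta q$ triangles are not covered.

**On the Hardcore Model Near Criticality.** The *hardcore model* with fugacities $\lambda_v\ge0$ gives an independent set $I$ probability proportional to $\prod_{v\in I}\lambda_v$. Yang [Yan26] observed that each color class of $\sigma\sim\mu$ is a mixture of hardcore models with $\lambda_v\approx1/a_v$. When $q=\Delta+O(1)$, we expect $a_v\approx q/e$, so these models are within $O(1/\Delta)$ of criticality in relative terms. This creates three difficulties.

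1. Comparing colorings with hardcore models costs $O(1/\Delta)$ in the spectral gap. We therefore need a hardcore gap that is *linear* in the distance to criticality.
2. The fugacities have relative fluctuations of order $\Delta^{-1/2}$. If $G$ has many 4-cycles, these do not average out over a neighborhood.
3. Triangles increase the fugacities.

To measure the short cycles, let $m(u,w)=|N(u)\cap N(w)|$ and define
$$\tau_v=\frac1{q^2}\sum_{u\in N(v)}m(u,v),\qquad \kappa_v=\frac1{q^3}\sum_{w\in V}m(v,w)^2=\frac1{q^3}\sum_{u,w\in N(v)}m(u,w).$$
These are normalized counts of closed walks of lengths 3 and 4 from $v$. The next theorem addresses all three difficulties.

**Theorem 1.4.** *Let $q\ge10^4$ and $2/q\le\delta\le1/2$. Suppose $G$ has maximum degree at most $q$ and every edge lies in at most $10^{-4}q$ triangles. Let $\omega\in[0.999,1.001]^V$ and $\Omega_v=\frac1q\sum_{u\in N(v)}\omega_u$. If*
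$$0\le\lambda_v\le\frac{e\,\omega_v}{q}\big(2-\Omega_v+1.4\tau_v+10^{-5}\kappa_v-\delta\big)\qquad\forall v\in V,\tag{1}$$
*then every function $f$ of the hardcore model satisfies*
$$\operatorname{Var}f\le\frac C\delta\,\mathbb E\sum_{v\in I}\big(f(I)-f(I-v)\big)^2 .$$

The term $10^{-5}\kappa_v$ will absorb the fluctuations. The coefficient $1.4$ matters because it exceeds $e/2$: triangles can raise the typical fugacity by a factor of at most about $1+\frac e2\tau_v$.

We will use the standard Bochner identity for the hardcore model [BCDP06, KKO13, GJM+26]. Write
$$n_v=\mathbf 1[v\in I],\qquad \mathbf 1_v=\mathbf 1[I\cap N[v]=\emptyset],\qquad \nabla_vf=f(I+v)-f(I-v).$$
For each $v$, let $x_v$ be a function that is defined when $I\cap N(v)=\emptyset$ and does not depend on $n_v$. Put $\operatorname{div}x=\sum_v(n_v-\lambda_v\mathbf 1_v)x_v$.

**Lemma 1.5.** *We have $\mathbb E[f\operatorname{div}x]=\sum_v\mathbb E[n_vx_v\nabla_vf]$. Moreover, term by term,*
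$$\mathbb E(\operatorname{div}x)^2=\sum_v\lambda_v(1+\lambda_v)\mathbb E[\mathbf 1_vx_v^2]+\sum_{u\sim v}\lambda_u\lambda_v\mathbb E[\mathbf 1_u\mathbf 1_vx_ux_v]+\sum_{u\not\sim v}\lambda_u\lambda_v\mathbb E[\mathbf 1_u\mathbf 1_v\nabla_ux_v\nabla_vx_u].\tag{2}$$

*Proof.* Adding $v$ to $I$ gives $\mathbb E[n_v\Psi(I)]=\lambda_v\mathbb E[\mathbf 1_v\Psi(I+v)]$ for any $\Psi$, which proves the first identity. For (2), expand the square. Use this relation once on the diagonal and twice for $u\not\sim v$, and use $n_un_v=n_u\mathbf 1_v=0$ for $u\sim v$. ∎

### 1.2 Prior Works

On general graphs, coupling gives rapid mixing for $q>2\Delta$ [Jer95], for $q>11\Delta/6$ [Vig00], and for $q\ge1.809\Delta$ at large degree [CV25]. Bochner-type arguments recently gave $1.7408\Delta$ [LO26] and $(1+1/e+\epsilon)\Delta$ [Yan26], again at large degree. The latter also improves on the bound $1.763\Delta$ for triangle-free graphs [GKM15, CGŠV21, FGYZ21].

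For $q\ge(1+\epsilon)\Delta$ and large $\Delta$, rapid mixing is known under girth assumptions [JMV26], and Chen and Liu [CL26] need only girth five. A preprint of Shao and Shi [SS26] also concerns colorings near the maximum degree. We know it only by its title and have not been able to compare results.

An additive constant was known when the girth is sufficiently large in terms of $\Delta$ ($q\ge\Delta+3$, [CLMM23]) and for line graphs ($q\ge\Delta+5$, [Haq26]). To our knowledge, it was not known for bipartite graphs or for any fixed girth.

**On the Techniques.** The closest work is Yang's [Yan26]. From it we take the hidden hardcore model and the plan of splitting $\|Lf\|^2$ by color; see also [LO26, Haq26]. Yang uses the worst-case bound $a_v\ge q-\Delta$, which is the source of the constant $1+1/e$.

Localizing the Bochner identity to stars is due to Chen and Liu [CL26]. Our use of Weitz's recursion builds on the square-root potential and connective constant bounds of [SSŠY17], and our treatment of triangles is in the spirit of the drag move of [DG00]. We also use the localization scheme behind field dynamics [CFYZ21, CE22, CCYZ25]. Section 4 is a quadratic-form version of local uniformity [DF03], proved by Stein's method as in [Cha07].

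## 2 Proof of Theorem 1.2

Put $k=q-\Delta$ and $\delta=k/q$, so that $a_v\ge k$ always. We first take $\eta$ sufficiently small, and then $k$ sufficiently large. The constants $C$ do not depend on either choice.

We must control the available colors under the unknown measures that arise from an eigenfunction. Fix a color $c$, let $I=\sigma^{-1}(c)$, and let $j_v=|N(v)\cap I|$. Let $\mathbb E^c_w$ be conditional expectation given $\sigma_{V-w}$ and $I$. It resamples $\sigma_w$ from $A_w-c$ if $w\notin I$, and does nothing if $w\in I$. Define
$$\mathcal D_c(\varphi)=\sum_w\|\varphi-\mathbb E_w^c\varphi\|^2,\qquad \mathcal N_c(\varphi)=\frac1{\sqrt k}\Big(\mathcal D_c(\varphi)+\delta\,\mathcal E(\varphi)+\delta\|\varphi\|^2\Big).$$

**Definition 2.1.** A function $X(\sigma)\ge0$ is *negligible* if $\mathbb E[\varphi^2X]\le C\mathcal N_c(\varphi)$ for all $\varphi$.

The constant function $1/q$ is negligible. So are averages and bounded sums of negligible functions.

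Fix a smooth nonincreasing function $\psi:[0,\infty)\to[0.999,1.001]$ with bounded first two derivatives, such that $\psi(1)=1$ and $\psi(y)\ge1/y$ for $y\ge0.9995$. Set
$$F_v=\Big(\frac q{a_v}-40\Big)_+,\qquad \omega_v=\psi\Big(\frac{e(1+1.4\tau_v)a_v}q\Big),\qquad\Omega_v=\frac1q\sum_{u\in N(v)}\omega_u,\qquad z_1=\frac{0.9996}e .$$

**Proposition 2.2.** *For every color $c$ and vertex $v$, the following functions are negligible:*
$$F_v,\qquad j_v/q,\qquad \mathbf 1[a_v<z_1q],\qquad \big(\Omega_v-1+\delta/2-10^{-5}\kappa_v\big)_+ .$$

We prove this in Section 4. By distinguishing whether $a_v\ge q/80$, we also have
$$q/a_v^2\le C(F_v/k+1/q),\tag{3}$$
so $q/a_v^2$ is negligible.

Glauber dynamics is irreducible because $q\ge\Delta+2$. Let $\gamma$ be the smallest positive eigenvalue of $L$. We must show that $\gamma\ge\delta/C$, so assume $\gamma\le\delta$. Choose $f$ with $Lf=\gamma f$ and $\mathcal E(f)=1$, so that $\|Lf\|^2=\gamma$. Define
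$$g_v=Q_vf,\qquad\varphi_{v,c}=\mathbf 1[\sigma_v=c]\,g_v,\qquad T_c=\sum_vQ_v\varphi_{v,c},\qquad\mathcal N=\sum_{v,c}\mathcal N_c(\varphi_{v,c}).$$
Then $\sum_cT_c=Lf$ and $\sum_{v,c}\|\varphi_{v,c}\|^2=1$. We need one calculation on a single edge, whose proof is deferred to Appendix A.

**Claim 2.3.** *For $u\sim v$, let $\mathcal R_p=\mathbb E[(g_u^2+g_v^2)(a_u^{-p}+a_v^{-p})]$. Then*
$$\langle g_u,g_v\rangle\ge\tfrac12\|Q_vg_u\|^2-C\mathcal R_1,\qquad \sum_{c\ne c'}\langle Q_u\varphi_{u,c},Q_v\varphi_{v,c'}\rangle\ge\tfrac12\|Q_vg_u\|^2-C\mathcal R_2 .$$

**Lemma 2.4.** *We have $\sum_c\|T_c\|^2\le\gamma+C\delta/\sqrt k$ and $\mathcal N\le C\delta/\sqrt k$.*

*Proof.* Let $S=\sum_{u\ne v}\|Q_vg_u\|^2$ and $\mathcal D=\sum_{u,c}\mathcal D_c(\varphi_{u,c})$. A conditional mean minimizes squared error, so
$$\mathcal D\le\sum_{u\ne v}\mathbb E\big[\mathbf 1[\sigma_u\ne\sigma_v](Q_vg_u)^2\big]\le S.\tag{4}$$
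Also $\sum_{u,c}\mathcal E(\varphi_{u,c})\le S+1$, and hence $\mathcal N\le(\mathcal D+\delta S+2\delta)/\sqrt k$.

By Proposition 2.2 and (3), the sum of $\mathcal R_1$ over all edges is at most $C+C\mathcal N$, and the sum of $\mathcal R_2$ is at most $C\mathcal N$. If $u\not\sim v$, then $Q_u$ and $Q_v$ commute, so $\langle g_u,g_v\rangle=\|Q_vg_u\|^2$. Expanding $\|Lf\|^2$ therefore gives $\gamma\ge S/2-C-C\mathcal N$. For large $k$ this forces $S\le C$, and so
$$\mathcal N\le(\mathcal D+C\delta)/\sqrt k.\tag{5}$$

Next, we have
$$\|Lf\|^2-\sum_c\|T_c\|^2=\sum_{u,v}\sum_{c\ne c'}\langle Q_u\varphi_{u,c},Q_v\varphi_{v,c'}\rangle .$$
For $u=v$, the inner sum is $\|g_v\|^2-\sum_c\|Q_v\varphi_{v,c}\|^2\ge0$. For $u\not\sim v$, commutation shows that it equals
$$\sum_{c\ne c'}\langle Q_v\varphi_{u,c},Q_u\varphi_{v,c'}\rangle=\mathbb E\big[\mathbf 1[\sigma_u\ne\sigma_v](Q_vg_u)^2\big].$$
For $u\sim v$, we use Claim 2.3. Together with (4), this gives $\gamma\ge\sum_c\|T_c\|^2+\mathcal D/2-C\mathcal N$. Both claims now follow from (5) and $\gamma\le\delta$. ∎

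It remains to bound $\sum_c\|T_c\|^2$ from below. Fix $c$. Following [Yan26], obtain a coloring $\xi$ from $\sigma$ by independently recoloring each $v\in I$ with a uniform color from $A_v-c$. Put $\lambda_v=1/(a_v(\xi)-1)$. A pair $(\xi,I)$, where $\xi$ is a proper coloring avoiding $c$ and $I$ is an independent set, has probability proportional to $\prod_{v\in I}\lambda_v$. So given $\xi$, the set $I$ is hardcore with fugacities $\lambda$. We continue to write $a_v$ for $a_v(\sigma)$, and note that
$$a_v-1-j_v\le1/\lambda_v\le a_v.\tag{6}$$

When $c\in A_v$, let $g_{v,c}$ be the value of $g_v$ after $v$ is recolored with $c$, and set $x_v=g_{v,c}/(1+\lambda_v)$. In this case $\lambda_v=1/(a_v-1)$. It follows that $Q_v\varphi_{v,c}=(n_v-\lambda_v\mathbf 1_v)x_v$, that is, $T_c=\operatorname{div}x$.

The fugacities $\lambda$ need not satisfy (1), so we freeze the excess particles. Let
$$\hat\omega_v=\psi\Big(\frac{e(1+1.4\tau_v)}{q\lambda_v}\Big),\qquad\hat\Omega_v=\frac1q\sum_{u\in N(v)}\hat\omega_u,$$
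$$\tilde\lambda_v=\min\Big\{\lambda_v,\ \frac{e\,\hat\omega_v}q\big(2-\hat\Omega_v+1.4\tau_v+10^{-5}\kappa_v-\delta/2\big)\Big\},\qquad\rho_v=\frac{\tilde\lambda_v}{\lambda_v}.$$
These depend only on $\xi$. Independently declare each $v\in I$ *mobile* with probability $\rho_v$, and *frozen* otherwise. Given $\xi$ and the frozen set, the mobile set is hardcore with fugacities $\tilde\lambda$, set to zero on the frozen vertices and their neighbors. Theorem 1.4 applies to this model with parameter $\delta/2$. Let $\tilde n_v$ indicate that $v$ is mobile, and put
$$\tilde T_c=\sum_v(\tilde n_v-\tilde\lambda_v\mathbf 1_v)x_v.$$

Freezing is rare in the sense we need. By (6), $|\hat\omega_u-\omega_u|\le C(1+j_u)/q$. If $j_v\le1$ and $a_v\ge z_1q$, the choice of $\psi$ gives $\lambda_v\le e\hat\omega_v(1+1.4\tau_v)/q$, and therefore
$$1-\rho_v\le(\hat\Omega_v-1+\delta/2-10^{-5}\kappa_v)_+.$$
So Proposition 2.2 provides negligible functions $R_v(\sigma)$ such that
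$$1-\rho_v\le R_v\quad\text{and}\quad q\lambda_v\le C(1+F_v)\qquad\text{whenever }j_v\le1.\tag{7}$$

**Lemma 2.5.** *We have $\sum_c\mathbb E\tilde T_c^2\le\sum_c\|T_c\|^2+C\mathcal N$.*

*Proof.* We compare the expansions (2) for $\tilde T_c$ and $T_c$. The diagonal terms can only decrease.

By $2|x_ux_v|\le x_u^2+x_v^2$, the adjacent terms increase by at most
$$\sum_v\mathbb E\Big[\lambda_v\mathbf 1_vx_v^2\sum_{u\in N(v)}\lambda_u\mathbf 1_u(1-\rho_u\rho_v)\Big].$$
In the $v$th term, change variables by adding $v$ to $I$. This turns $\lambda_v\mathbf 1_vx_v^2$ into $n_vx_v^2\le\varphi_{v,c}^2$. Afterwards $j_v=0$, and $j_u=1$ for every contributing $u$. By (7), the term is at most
$$\mathbb E\Big[\varphi_{v,c}^2\cdot\frac Cq\sum_{u\in N(v)}(F_u+R_u+R_v)\Big]\le C\mathcal N_c(\varphi_{v,c}).$$

For $u\not\sim v$, the term of $T_c$ equals $\langle Q_u\varphi_{u,c},Q_v\varphi_{v,c}\rangle=\mathbb E[n_un_v(Q_ug_v)^2]$. Since
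$$\nabla_ux_v\,\nabla_vx_u=\frac{\nabla_ug_{v,c}}{1+\lambda_u}\cdot\frac{\nabla_vg_{u,c}}{1+\lambda_v},$$
the AM–GM inequality and $\tilde\lambda\le\lambda$ bound the nonadjacent terms of $\tilde T_c$ by
$$\sum_{u\not\sim v}\mathbb E\Big[n_un_v\frac{(\nabla_ug_{v,c})^2}{(1+\lambda_u)^2}\Big].$$
Given $\sigma$ with $u,v\in I$, the color $\xi_u$ is uniform on $A_u-c$. So $\nabla_ug_{v,c}$ has conditional mean $(1+\lambda_u)Q_ug_v$, which reproduces the term of $T_c$ exactly. Its conditional variance $\Psi$ is the variance of $g_v$ as the color of $u$ ranges over $A_u-c$. Since $\Psi$ does not depend on $\sigma_u$,
$$\mathbb E[n_un_v\Psi]\le\tfrac2k\,\mathbb E[(1-n_u)n_v\Psi]=\tfrac2k\|\varphi_{v,c}-\mathbb E^c_u\varphi_{v,c}\|^2.$$
These errors sum to at most $C\mathcal N$. ∎

*Proof of Theorem 1.2.* View $f$ as a function of $(\xi,I)$. For $v\in I$, the difference $\nabla_vf$ compares $\sigma$ with its recoloring at $v$ by $\xi_v$. Averaging over $\xi_v$ gives
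$$\sum_{v,c}\mathbb E[n_vx_v\nabla_vf]=\sum_{v,c}\|\varphi_{v,c}\|^2=1,\qquad\sum_{v,c}\mathbb E[n_v(\nabla_vf)^2]=\sum_v\mathbb E\Big[\frac{2a_v}{a_v-1}g_v^2\Big]\le4.$$
By Lemma 1.5, Cauchy–Schwarz and (7),
$$\sum_c\mathbb E[f\tilde T_c]=\sum_{v,c}\mathbb E[\rho_vn_vx_v\nabla_vf]\ge1-C\sqrt{\mathcal N}\ge\tfrac12 .$$
On the other hand, $\tilde T_c$ has mean zero given $\xi$ and the frozen set. By Theorem 1.4, the expected conditional variances of $f$, summed over $c$, are at most $C/\delta$. Hence Cauchy–Schwarz gives $\frac14\le\frac C\delta\sum_c\mathbb E\tilde T_c^2$. Lemmas 2.4 and 2.5 now yield
$$\delta/C\le\gamma+C\delta/\sqrt k .$$
For sufficiently large $k$, we conclude that $\gamma\ge\delta/(2C)$. The mixing bound follows because the transition matrix is positive semidefinite and every coloring has probability at least $q^{-n}$. ∎

## 3 A Linear Spectral Gap for the Hardcore Model

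In this section we prove Theorem 1.4. Set $\zeta=10^{-4}$ and $\theta_v=\delta+\tau_v+\kappa_v\le2$. Condition (1) implies $\lambda_v\le6/q$, and it is preserved when fugacities decrease.

We combine two estimates. Weitz's recursion bounds covariances with a *gain* of order $\theta_v$ at each vertex. The Bochner identity gives a linear spectral gap with a *loss* of order $\theta_v$. Because the orders match, we can pass from one to the other at constant cost.

**Lemma 3.1.** *Assume (1), and let $p_v=\mathbb En_v$. Then $\sum_u\theta_u|\operatorname{Cov}(n_u,n_v)|\le Cp_v$ for every $v$.*

*Proof.* Let $f=\sum_us_un_u$, where $|s_u|\le\theta_u$. For $U\subseteq V$, let $Z(U)$ be the partition function of the model on $G[U]$, and let $M(U)$ be the mean of $f$ in that model. For $v\in U$, define
$$p(U,v)=\frac{\lambda_vZ(U\setminus N[v])}{Z(U)},\qquad D(U,v)=\big|s_v+M(U\setminus N[v])-M(U-v)\big|.$$
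Since $|\operatorname{Cov}(f,n_v)|\le p_vD(V,v)$, it suffices to show that $D(V,v)\le C$.

We record the vertices missing near $v$ by
$$m_1(U,v)=\frac{|N(v)\setminus U|}q,\qquad m_2(U,v)=\frac1q\sum_{u\in N(v)}m_1(U,u)=\frac1{q^2}\sum_{w\notin U}m(v,w).$$
Put $h=0.97\min\{m_1,\zeta\}+\zeta(2m_1+m_2)$. Then $0\le h\le4\zeta$, and $h(U,v)$ can only increase when $U$ shrinks. With $K=10^6$, we prove by induction on $|U|$ that
$$p(U,v)\,D(U,v)^2\le\frac{K^2\omega_v}q\,e^{-h(U,v)}.\tag{8}$$

Fix $v\in U$ and an ordering of $V$. Let $R=U\setminus N[v]$ and $B_0=U\cap N(v)$. For $u\in N(v)$, set
$$U_u=R\cup\{u\}\cup\{w\in B_0:w<u,\ w\not\sim u\},\qquad\beta_u=\frac{\omega_u}qe^{-h(U_u,u)}\ge\frac{0.998}q .$$
For $B\subseteq B_0$, let $E(B)$ be the set of edges inside $B$, and define
$$\Gamma(B)=|M(R\cup B)-M(R)|,\qquad S(B)=\log\frac{Z(R\cup B)}{Z(R)},\qquad\Phi(B)=\sum_{u\in B}\beta_u-\frac{0.99}{q^2}|E(B)|.$$
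Each vertex of $N(v)$ has at most $\zeta q$ neighbors in $N(v)$. So adding a vertex to $B$ increases $\Phi$ by at least $0.997/q$.

*Step 1: a bound on $\Gamma$.* We show by induction on $|B|$ that
$$\Gamma(B)\le\tfrac K2\big(S(B)+\Phi(B)\big).\tag{9}$$
This is trivial for $B=\emptyset$. Otherwise, let $u=\max B$, $B'=B\setminus N[u]$, $U'=R\cup B'\cup\{u\}$ and $p=p(R\cup B,u)$. Conditioning on whether $u$ is occupied gives
$$\Gamma(B)\le(1-p)\Gamma(B-u)+p\,\Gamma(B')+p\,D(U',u).$$
The fractions defining $p$ and $p(U',u)$ have the same numerator, so $p\le p(U',u)$. Since $U'\subseteq U_u$ and $|U'|<|U|$, hypothesis (8) gives $pD(U',u)\le K\sqrt{p\beta_u}$.

Let $j=|N(u)\cap B|$ and $d=0.997j/q\le\zeta$. We have
$$\Phi(B')\le\Phi(B-u)-d,\qquad S(B')\le S(B-u)\le S(B)-p,\qquad2\sqrt{p\beta_u}\le p(1+d)+\frac{\beta_u}{1+d}.$$
Therefore
$$\tfrac2K\Gamma(B)\le S(B-u)+\Phi(B-u)-pd+p(1+d)+\frac{\beta_u}{1+d}\le S(B)+\Phi(B-u)+\beta_u-\frac{\beta_ud}{1+d}.$$
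Since $\beta_ud/(1+d)\ge0.99j/q^2$, this proves (9).

*Step 2: the gain from short cycles.* The set $U_u$ misses every common neighbor of $u$ and $v$, every neighbor of $u$ outside $U$, and every $w\in N(v)$ with $w>u$. Using these three facts in the three terms of $h$ gives
$$\frac1q\sum_{u\in N(v)}h(U_u,u)\ge0.97\tau_v+2\zeta m_2(U,v)+\frac\zeta2\Big(\kappa_v-\frac1q\Big).$$
Also, $|E(B_0)|/q^2\ge\tau_v/2-\zeta m_1(U,v)$. Write $\Phi=\Phi(B_0)$ and $S=S(B_0)$. Since $\omega_u(1-e^{-h})\ge0.99h$, we obtain
$$\begin{aligned}\Omega_v-\Phi&=\frac1q\sum_{u\in N(v)}\omega_u\big(1-e^{-h(U_u,u)}\big)+\sum_{u\in N(v)\setminus U}\beta_u+\frac{0.99}{q^2}|E(B_0)|\\&\ge1.45\tau_v+0.4\zeta\kappa_v+0.997m_1(U,v)+\zeta m_2(U,v)-1/q\\&\ge1.45\tau_v+0.4\zeta\kappa_v+h(U,v)-1/q.\end{aligned}\tag{10}$$

*Step 3: closing the induction.* We have $p(U,v)\le\lambda_ve^{-S}$, and (9) gives $D(U,v)\le\theta_v+\frac K2(S+\Phi)$. Apply $y\le e^{y-1}$, first with $y=(S+\Phi)/2$ and then to the last factor in (1). This gives
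$$p(U,v)D(U,v)^2\le K^2\lambda_ve^{\Phi-2+6\theta_v/K}\le\frac{K^2\omega_v}q\exp\Big(\Phi-\Omega_v+1.4\tau_v+10^{-5}\kappa_v-\delta+\frac{6\theta_v}K\Big).$$
By (10) and $\delta\ge2/q$, the exponent is at most $-h(U,v)$. This proves (8). Finally, $S\le6$ and $\Phi\le2$, so $D(V,v)\le5K$. ∎

**Lemma 3.2.** *Suppose $\lambda_v\le6/q$ for all $v$. Let $x_v=\nabla_vf$ and $e_v=\lambda_v\mathbb E[\mathbf 1_vx_v^2]$. For an absolute constant $C_*$,*
$$\mathbb E(\operatorname{div}x)^2\ge\frac12\sum_v\Big(2-\Omega_v-\frac{q\lambda_v}{e\,\omega_v}(1+C_*\theta_v)\Big)e_v .$$

*Proof.* For $u\not\sim w$, let $H_{uw}=\lambda_u\lambda_w\mathbb E[\mathbf 1_u\mathbf 1_w(\nabla_u\nabla_wf)^2]$. We share this term equally among the common neighbors of $u$ and $w$ by setting
$$H_v=\sum_{u,w\in N(v),\ u\not\sim w}\frac{H_{uw}}{m(u,w)}.$$
By (2) and Cauchy–Schwarz,
$$\mathbb E(\operatorname{div}x)^2\ge\sum_v\big(e_v+H_v-\sqrt{\lambda_ve_vY_v}\big),\qquad Y_v=\mathbb E\Big[\mathbf 1_v\Big(\sum_{u\in N(v)}\lambda_u\mathbf 1_ux_u\Big)^2\Big].\tag{11}$$

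To bound $Y_v$, condition on a value of $I\setminus N(v)$ that does not contain $v$, and write $\mathbb E'$ for the conditional expectation. Then $J=I\cap N(v)$ is hardcore on some set $W\subseteq N(v)$. The conditional contribution to $Y_v$ is $\big(\sum_{u\in W}\lambda_ux_u(\emptyset)\big)^2/Z(W)$, where we regard $x_u$ as a function of $J$. We split $x_u(\emptyset)$ into its mean $\bar x_u=\mathbb E'[x_u\mid\mathbf 1_u=1]$ and a remainder.

Let $\Lambda=\sum_{u\in W}\lambda_u$. A union bound gives $\mathbb E'\mathbf 1_u\ge1-6(m(u,v)+1)/q\ge\frac12$ for $u\in W$. This remains true if the fugacities are multiplied by $t\in[0,1]$, and the derivative of $\log Z(W)$ in $t$ is $\sum_{u\in W}\lambda_u\mathbb E'_t\mathbf 1_u$. Hence
$$\log Z(W)\ge\Lambda-C\theta_v,\qquad\sum_{u\in W}\frac{\lambda_u}{\mathbb E'\mathbf 1_u}\le\Lambda+C\theta_v.$$
By Cauchy–Schwarz and $\Lambda e^{-\Lambda}\le1/e$,
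$$\frac1{Z(W)}\Big(\sum_{u\in W}\lambda_u\bar x_u\Big)^2\le\frac{1+C\theta_v}e\sum_{u\in W}\lambda_u\mathbb E'[\mathbf 1_ux_u^2].$$

For the remainder, telescope $x_u(J)-x_u(\emptyset)$ by inserting the elements of $J$ in increasing order. Given $\mathbf 1_u=1$, the probability that $J'+w$ is the initial segment of $J$ ending at $w$ is at most $e^6\lambda_w$ times the probability that $J=J'$. Thus
$$\sum_{u\in W}\lambda_u|x_u(\emptyset)-\bar x_u|\le C\sum_{u,w\in W,\ u\not\sim w}\lambda_u\lambda_w\mathbb E'\big[\mathbf 1_u\mathbf 1_w|\nabla_u\nabla_wf|\big].$$
By Cauchy–Schwarz with weights $m(u,w)$, the expected square of the right side is at most $Cq\kappa_vH_v$. Altogether,
$$\sqrt{Y_v}\le\Big(\frac{1+C\theta_v}e\sum_{u\in N(v)}e_u\Big)^{1/2}+(Cq\kappa_vH_v)^{1/2}.$$
Two applications of AM–GM give
$$\sqrt{\lambda_ve_vY_v}\le\frac{q\lambda_v}{2e\,\omega_v}(1+C_*\theta_v)e_v+\frac{\omega_v}{2q}\sum_{u\in N(v)}e_u+H_v .$$
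Substituting into (11) and summing over $v$ proves the lemma. ∎

*Proof of Theorem 1.4.* We omit vertices of fugacity zero from all sums. Lemma 3.1 and $2|y_uy_v|\le y_u^2+y_v^2$ give
$$\operatorname{Var}\Big(\sum_v\theta_vy_vn_v\Big)\le C\sum_v\theta_vp_vy_v^2$$
for every vector $y$. Take $y_v=\operatorname{Cov}(f,n_v)/p_v$ and apply Cauchy–Schwarz to $\operatorname{Cov}(f,\sum_v\theta_vy_vn_v)$. For every $f$, we obtain
$$\sum_v\frac{\theta_v}{p_v}\operatorname{Cov}(f,n_v)^2\le C\operatorname{Var}f.\tag{12}$$

Now reveal each $v\in I$ after an independent exponential time of rate $\theta_v$. Let $J_t$ be the set revealed by time $t$. Given the past, $I\setminus J_t$ is hardcore with fugacities $\lambda_ve^{-t\theta_v}$, set to zero on $J_t$ and its neighbors. These fugacities satisfy (1).

Computing $p_v$ and covariances in this conditional model, $v$ is revealed at rate $\theta_vp_v$. When this happens, the martingale $\mathbb E[f\mid J_t]$ jumps by $\operatorname{Cov}(f,n_v)/p_v$. So (12) gives
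$$\frac d{dt}\mathbb E\operatorname{Var}(f\mid J_t)\ge-C\,\mathbb E\operatorname{Var}(f\mid J_t).$$
At time $T=C_*+4$, we therefore have $\operatorname{Var}f\le C\,\mathbb E\operatorname{Var}(f\mid J_T)$.

By (1), $q\lambda_v/(e\omega_v)\le(2-\Omega_v)(1+3\theta_v)$. For the model at time $T$, each bracket in Lemma 3.2 is thus at least
$$(2-\Omega_v)\big(1-(1+3\theta_v)(1+C_*\theta_v)e^{-T\theta_v}\big)\ge0.999(1-e^{-\delta})\ge\delta/2 .$$
The operator $f\mapsto\operatorname{div}\nabla f$ is self-adjoint, has quadratic form $\sum_ve_v$, and vanishes only on constants. By Lemma 3.2, its nonzero eigenvalues at time $T$ are at least $\delta/4$. Hence
$$\mathbb E\operatorname{Var}(f\mid J_T)\le\frac4\delta\,\mathbb E\sum_{v\in I\setminus J_T}(\nabla_vf)^2,$$
and the theorem follows. ∎

## 4 Local Uniformity

In this section we prove Proposition 2.2, in the notation of Section 2. Fix the color $c$. We call $D_w$ an *increment at $w$* if $\mathbb E^c_wD_w=0$. Let $\operatorname{osc}_w\chi(\sigma)$ be the largest absolute change in $\chi$ caused by a proper recoloring of $w$ in $\sigma$. The following lemma shows that sums of increments are small against $\varphi^2$.

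**Lemma 4.1.** *Let $D_w$ be increments with $|D_w|\le b_w$ for constants $b_w$, and let $B=\sum_wb_w^2$. For all functions $\varphi$ and $\chi\ge0$,*
$$\mathbb E\Big[\varphi^2\chi\sum_wD_w\Big]\le\mathcal N_c(\varphi)+2\,\mathbb E\Big[\varphi^2\Big(\sqrt k\,B\chi^2+\sum_wb_w\operatorname{osc}_w\chi\Big)\Big].$$

*Proof.* Let primes denote values after resampling $w$ according to $\mathbb E^c_w$. Then $\mathbb E[\varphi^2\chi D_w]\le b_w\mathbb E|\varphi^2\chi-\varphi'^2\chi'|$. We have
$$|\varphi^2\chi-\varphi'^2\chi'|\le\min\{\chi,\chi'\}\,|\varphi^2-\varphi'^2|+(\varphi^2+\varphi'^2)|\chi-\chi'|.$$
By AM–GM, $b_w$ times the first term is at most
$$\frac{(\varphi-\varphi')^2}{2\sqrt k}+\sqrt k\,b_w^2(\varphi^2\chi^2+\varphi'^2\chi'^2).$$
Take expectations and sum over $w$. ∎

We first rule out nearly frozen neighborhoods.

**Lemma 4.2.** *The functions $F_v$ and $j_v/q$ are negligible.*

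*Proof.* Let $N'=N(v)\setminus I$. For $w\in N'$, let $\pi_w$ be uniform on $A_w-c$, and define
$$P_w=\mathbf 1[\sigma_w\in\sigma(N'-w)],\qquad V_w(b)=\sum_{w'\in N'\setminus N[w]}\pi_{w'}(b),\qquad O_w=\min\{1,V_w(\sigma_w)\}.$$
The function $V_w(\cdot)$ does not depend on $\sigma_w$. At least $q-a_v-1$ distinct colors appear on $N'$, and $|N'|<q$. Hence $\sum_wP_w\le2a_v$. Treating repeated and unrepeated colors separately gives
$$\sum_wO_w\le\sum_wP_w+\sum_{w'}\pi_{w'}\big(\sigma(N'-w')\big)=\sum_w(P_w+\mathbb E_w^cP_w).$$
Put $D_w=2(\mathbb E^c_wP_w-P_w)+(\mathbb E^c_wO_w-O_w)$ for $w\in N'$, and $D_w=0$ otherwise. These are increments with $|D_w|\le3$, and
$$\sum_w\mathbb E^c_w(P_w+O_w)\le6a_v+\sum_wD_w.\tag{13}$$

A color $b\sim\pi_w$ either equals $\sigma_w$, or lies in $\sigma(N'-w)$, or has $V_w(b)\ge1$, or else lies in $A_v$ and has $V_w(b)<1$. Summed over $w\in N'$, the first event has probability at most $2q/k$, and the next two are bounded by (13).

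In the last event, $\sum_{w'\in N'}\pi_{w'}(b)<1+t_w$, where $t_w=\sum_{w'\in N'\cap N[w]}2/a_{w'}$. So the vertices with $t_w\le q/(4a_v)$ together contribute at most $1+q/(4a_v)$ for each $b\in A_v$, and at most $a_v+q/4$ in total. The number of other vertices is at most
$$\frac{4a_v}q\sum_wt_w\le16\eta a_v\sum_{w\in N(v)}\frac1{a_w}\le16\eta a_v(40+\bar F_v),\qquad\text{where }\bar F_v=\frac1q\sum_{w\in N(v)}F_w .$$
Therefore
$$q-a_v-1\le|N'|\le\frac{2q}k+7a_v+\frac q4+16\eta a_v(40+\bar F_v)+\sum_wD_w .$$
If $F_v>0$, then $a_v<q/40$, and this gives $q/4\le16\eta a_v\bar F_v+\sum_wD_w$. Multiply by $4F_v/q$ and use $a_vF_v\le q$. In all cases, we obtain
$$F_v\le64\eta\bar F_v+\frac{4F_v}q\sum_wD_w .$$

Apply Lemma 4.1 with $\chi=4F_v/q$. We have $B\le9q$ and $F_v\le q/k$, and (3) gives $\operatorname{osc}_wF_v\le2q/a_v^2\le C(F_v/k+1/q)$. Thus
$$\mathbb E[\varphi^2F_v]\le C\mathcal N_c(\varphi)+\big(64\eta+C/\sqrt k\big)\max_u\mathbb E[\varphi^2F_u].$$
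Maximizing over $v$ shows that $F_v$ is negligible.

Finally, writing $\varphi=\mathbb E_w\varphi+Q_w\varphi$ gives $\mathbb E[\varphi^2n_w]\le2\mathbb E[\varphi^2/a_w]+2\|Q_w\varphi\|^2$. Hence
$$\mathbb E[\varphi^2j_v]\le2\mathbb E[\varphi^2(40+\bar F_v)]+2\mathcal E(\varphi).$$
Since $1/q\le\delta/\sqrt k$, the function $j_v/q$ is negligible. ∎

We can now resample most of a neighborhood at once. The following estimate is verified in Appendix A.

**Claim 4.3.** *Let $H$ have at most $q$ vertices and maximum degree at most $\eta q$. Give each vertex $w$ a list $L_w\subseteq[q]$ of size at least $z'q$, where $z'\ge1/90$. In a uniformly random proper list coloring of $H$, the expected number of unused colors is at least*
$$q\exp\Big(-1-\Big(\frac1{z'}+C\eta\Big)\frac{|E(H)|}{q^2}-\frac Cq\Big).$$

**Lemma 4.4.** *For each $v$ and $z\in[1/80,1/e]$, there is a conditional expectation $\mathbb E'$ with the following properties.*

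1. *If $X$ is an $\ell$-Lipschitz function of $a_v/q$, then $X-\mathbb E'X=\sum_{w\in N(v)}D_w$ for increments with $|D_w|\le2\ell/q$.*
2. *The conditional variance of $a_v/q$ is at most $2/q$.*
3. *With $R=\frac Cq\big(1+\#\{w\in N(v):a_w<zq\}\big)$, we have*
$$\mathbb E'[a_v/q]\ge\exp\Big(-1-\Big(\frac1{2z}+C\eta\Big)\tau_v\Big)-R.$$

*Proof.* Let $W$ consist of those $w\in N(v)\setminus I$ for which at least $zq$ colors are absent from $N(w)\setminus N(v)$. This set is determined by $I$ and the coloring outside $N(v)$. Let $\mathbb E'$ condition on $I$, on $W$, and on the coloring outside $W$. The conditional law is a uniform list coloring of $G[W]$, with lists of size at least $(z-2\eta)q$.

The graph $G[W]$ has at most $q^2\tau_v/2$ edges. Every vertex $w\in N(v)\setminus W$ has color $c$ or has $a_w<zq$. So property 3 follows from Claim 4.3.

Run continuous-time Glauber dynamics on $W$, extended as usual to improper list assignments, and let $\mathcal P_t$ be its semigroup. Changing one vertex changes the update law of each neighbor by at most $100/q$ in total variation. Each vertex has at most $\eta q$ neighbors in $W$. By path coupling, $\mathcal P_tX$ is therefore $(\ell/q)e^{-t/2}$-Lipschitz in Hamming distance.

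It follows that $\Psi=\int_0^\infty(\mathcal P_tX-\mathbb E'X)\,dt$ is $(2\ell/q)$-Lipschitz and satisfies $X-\mathbb E'X=\sum_{w\in W}(\Psi-\mathbb E^c_w\Psi)$. This proves property 1, with $D_w=0$ for $w\notin W$. For $X=a_v/q$, the conditional variance equals $\sum_w\mathbb E'[(X-\mathbb E^c_wX)D_w]\le2/q$, which is property 2. ∎

*Proof of Proposition 2.2.* Lemma 4.2 covers the first two functions.

For the third, apply Lemma 4.4 with $z=1/80$. The error $R$ is negligible because $\mathbf 1[a_w<q/80]\le F_w$. Since $\tau_v\le\eta$ is small,
$$a_v/q\ge0.9999/e-R-\sum_wD_w,\qquad|D_w|\le2/q,$$
for suitable increments on $N(v)$. Let $\chi\in[0,1]$ be a $C$-Lipschitz function of $a_v/q$ that equals $1$ below $z_1$ and $0$ above $0.9998/e$. Then $\chi\le C(R+\chi\sum_wD_w)$. We have $B\le4/q$ and $\sqrt k/q=\delta/\sqrt k$, so Lemma 4.1 shows that $\chi$ is negligible. Hence so is $\mathbf 1[a_v<z_1q]$.

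For the fourth, apply Lemma 4.4 at each $u\in N(v)$, now with $z=z_1$. The errors $R_u$ are negligible by the previous paragraph. Since $1/(2z_1)<1.36$ and $\eta$ is small,
$$\mathbb E'\big[e(1+1.4\tau_u)a_u/q\big]\ge(1+1.4\tau_u)e^{-1.37\tau_u}-CR_u\ge1-CR_u .$$
Taylor's theorem for $\psi$ and the variance bound give $\mathbb E'\omega_u\le1+CR_u$. Apply property 1 to each $\omega_u$, sum over $u\in N(v)$, and use $\Delta/q=1-\delta$. We obtain
$$Y:=\Omega_v-1+\delta\le\bar R+\sum_wD_w,$$
where $\bar R$ is negligible and the $D_w$ are increments. Both $|D_w|$ and $\operatorname{osc}_wY$ are at most $b_w=Cm(v,w)/q^2$, so $B\le C\kappa_v/q$.

Let $s=\delta/2+10^{-5}\kappa_v$ and $\chi=\min\{Y_+/s,1\}$. Then
$$(Y-s)_+\le\chi Y\le\bar R+\chi\sum_wD_w .$$
The two error terms in Lemma 4.1 satisfy $\sqrt k\,B\chi^2\le C\delta/\sqrt k$ and $\sum_wb_w\operatorname{osc}_w\chi\le B/s\le C/q$. Thus $(Y-s)_+$ is negligible, as required. ∎

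## 5 Future Directions

We used the bound on triangles to show that $a_v$ is typically of order $q$, and to compare gains with losses at first order in $\tau_v$. Inside a near-clique, $a_v$ can be as small as $q-\Delta$, so a different argument is needed there.

**Question 5.1.** Does Theorem 1.2 hold without any assumption on triangles?

**Question 5.2.** Can $C_0$ be reduced to $2$ in the color requirement for triangle-free graphs?

Our argument recombines the color classes only in $L^2$. Unlike Weitz's reduction, it gives neither strong spatial mixing nor a deterministic algorithm.

**Question 5.3.** Is there an FPTAS for colorings of bounded-degree triangle-free graphs with $\Delta+O(1)$ colors?

## Appendix A: Verifying the Local Estimates

*Proof of Claim 2.3.* Condition on the coloring outside $\{u,v\}$, and take all norms in the conditional law. The pair $(i,j)=(\sigma_u,\sigma_v)$ is uniform on $\{(i,j)\in A\times B:i\ne j\}$ for some lists $A,B$. Put
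$$r=\frac1{|A|}+\frac1{|B|}\le\frac1{a_u}+\frac1{a_v}\le\frac2k,\qquad R=\|g_u\|^2+\|g_v\|^2.$$
The number of pairs is $Z=|A||B|(1+O(r))$.

Write $f=\text{const}+\alpha(i)+\beta(j)+h(i,j)$, where $\sum_A\alpha=\sum_B\beta=0$ and $h$ is orthogonal to every function of a single coordinate. Extend $\alpha$ and $\beta$ by zero to $[q]$. Then
$$g_u=\alpha(i)+\frac{\alpha(j)}{|A|-1}+h,\qquad g_v=\beta(j)+\frac{\beta(i)}{|B|-1}+h .$$
Both marginals are within a factor of two of uniform. So the middle term of $g_u$ has norm at most $Cr\|\alpha(i)\|$, and consequently $\|\alpha(i)\|\le2\|g_u\|$. The same holds for $g_v$.

Let $s=\sum_c\alpha(c)\beta(c)$, so that $|s|/Z\le CrR$. We have
$$\mathbb E[\alpha(i)\beta(j)]=-\frac sZ,\qquad\frac{\mathbb E[\alpha(i)\beta(i)]}{|B|-1}=\frac{\mathbb E[\alpha(j)\beta(j)]}{|A|-1}=\frac sZ .$$
Hence
$$\langle g_u,g_v\rangle=\|h\|^2+\frac sZ+O(r^2R),\qquad\|Q_vg_u\|^2\le2\|h\|^2+Cr^2R.\tag{14}$$
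Averaging over the conditioning gives the first inequality.

For the second, note that $\varphi_{v,c}$ and $\mathbb E_v\varphi_{v,c}$ both vanish when $\sigma_u=c$, and symmetrically. Therefore
$$\sum_c\langle Q_u\varphi_{u,c},Q_v\varphi_{v,c}\rangle=\frac1Z\sum_{c\in A\cap B}\ \sum_{\substack{i\in A-c,\ j\in B-c\\i\ne j}}\frac{g_u(c,j)}{|A-j|}\cdot\frac{g_v(i,c)}{|B-i|}.\tag{15}$$
By Cauchy–Schwarz, including the terms with $i=j$ changes this by $O(r^2R)$. The inner sum then factorizes.

The function $\frac{|A|}{|A-j|}g_u$ differs from $\alpha(i)+h$ by at most $Cr\|g_u\|$ in norm, and $h$ has zero row sums. So
$$\frac{|A|}{|B|}\sum_{j\in B-c}\frac{g_u(c,j)}{|A-j|}=\alpha(c)+\epsilon(c),\qquad\text{where}\quad\sum_{c\in A\cap B}\epsilon(c)^2\le Cr^2|A|R.$$
The analogous formula holds for $g_v$, with the reciprocal prefactor. Multiplying the two shows that (15) equals $s/Z+O(r^2R)$. Subtract this from (14) and average over the conditioning. ∎

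*Proof of Claim 4.3.* We use the following marginal bounds. They remain valid if vertices are deleted and at most one color is removed from each list. Given all other colors, a vertex $x$ takes a given color with probability at most $(1+C\eta)/|L_x|$. By a union bound over its neighbors, it takes each color of its list with unconditional probability at least $(1-C\eta)/|L_x|$.

Order the vertices, and let $p_{w,b}=\Pr[\sigma_w=b\mid\sigma_x\ne b\text{ for all }x<w]$. The color $b$ is unused with probability $\prod_w(1-p_{w,b})$, and $p_{w,b}\le C/q$.

Fix a vertex $w$ of degree $d$ and a color $b\in L_w$. Color $H-w$ uniformly, with $b$ removed from the lists of all $x<w$. Let $Y_{b'}$ be the probability that no neighbor of $w$ receives $b'$. Then $p_{w,b}=Y_b/\sum_{b'\in L_w}Y_{b'}$. Put
$$o_{wx}=\frac{|L_w\cap L_x|}{|L_w||L_x|}\le\frac1{z'q}.$$
Since $d\le\eta q$, the first two Bonferroni inequalities give
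$$\sum_{b'\in L_w}Y_{b'}\ge|L_w|\Big(1-\sum_{x\sim w}o_{wx}-\frac{C\eta d}q\Big),\qquad Y_b\le1-\sum_{x\sim w,\ x>w}\frac{\mathbf 1[b\in L_x]}{|L_x|}+\frac{C\eta d}q .$$
Dividing and summing over $b\in L_w$ yields
$$\sum_bp_{w,b}\le1+\sum_{x\sim w,\ x<w}o_{wx}+\frac{C\eta d}q .$$
Hence $\sum_{w,b}p_{w,b}\le q+(1/z'+C\eta)|E(H)|/q$. The claim follows from $-\log(1-p_{w,b})\le(1+C/q)p_{w,b}$ and the AM–GM inequality over the $q$ colors. ∎
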